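\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ld}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\rhoo}{\vec\rho}
\newcommand{\muu}{\vec\mu}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\op}{\mathrm{op}}
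\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Phase diagram for the Schr\"odinger-wave system]
{The complete phase diagram of singular Gibbs measures for the three-dimensional Schr\"odinger-wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H30, 81T08, 35Q55, 35L70}
\keywords{Phase transition; singular Gibbs measure; Schr\"odinger-wave system; critical point; Pekar functional.}

\begin{abstract}
We decide, for every coupling constant $\ld$ and every size $K$ of the Wick-ordered mass cutoff, whether the Gibbs measure for the Schr\"odinger-wave system on $\T^3$ exists. Weak and strong coupling are separated by an explicit value $\ld_c$. At $|\ld|=\ld_c$ a second phase transition takes place, at an explicit cutoff size $K_c$, and the measure exists at the critical point $(\ld_c,K_c)$ itself. Whenever the measure exists, the whole sequence of truncated measures converges to it. In all other cases no subsequence converges, even in the space of distributions. For $|\ld|=\ld_c$ and $K>K_c$ we also find the exact divergence rate of the free energy and the blow-up profile of the wave component.
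\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Phase diagram of singular Gibbs measures}

The Schr\"odinger-wave, or Yukawa, system on $\T^3=(\R/2\pi\Z)^3$ couples a Schr\"odinger field $u$ to a wave field $w$ through the potential energy $\frac\ld2\int u^2w\,dx$. Under the Gibbs measure, $\partial_tw$ is an independent white noise, which we disregard. The law of $(u,w)$ is formally
\begin{equation}\label{formal}
d\rhoo(u,w)=Z^{-1}e^{-\frac\ld2\int_{\T^3}\wick{u^2}\,w\,dx-\infty}\,
\ind_{\{\int_{\T^3}\wick{u^2}\,dx\le K\}}\,d\mu(u)\,d\mu(w),
\end{equation}
where $\mu$ is the massive Gaussian free field. The potential energy is unbounded from below, and the mass cutoff, which goes back to Lebowitz, Rose, and Speer \cite{LRS}, is there to compensate for this.

In dimensions one and two the corresponding measure exists for all $\ld$ and $K$ \cite{LRS,BoZ,Seong2}. Seong \cite{Seong} discovered a phase transition in dimension three. For small $|\ld|$, a subsequence of the truncated measures converges to a limit that is singular with respect to the free field. For large $|\ld|$, no subsequence converges. This leaves open the uniqueness of the limit, the intermediate couplings, and above all the behavior at the transition. We settle these questions. Here is an informal version of the result; Theorem \ref{THM:main} is the precise one.

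\begin{theorem}
There are explicit constants $\ld_c\approx0.134$ and $K_c\approx55.98$ such that the Gibbs measure \eqref{formal} exists if and only if
\begin{equation}\label{region}
|\ld|<\ld_c,\qquad\text{or}\qquad|\ld|=\ld_c\ \text{ and }\ K\le K_c .
\end{equation}
In that case it is the limit of the whole sequence of truncated measures.
\end{theorem}

Thus the size of the cutoff matters at exactly one coupling strength.

\subsection{Main results}

We work in the setting of \cite{Seong}. The fields are real-valued, $dx$ is the normalized Lebesgue measure on $\T^3$, and $\jb n=(1+|n|^2)^{1/2}$. The measure $\mu$ is the law of $\sum_{n\in\Z^3}\jb n^{-1}g_ne^{in\cdot x}$, where the $g_n$ are standard Gaussians, independent apart from the relation $g_{-n}=\overline{g_n}$. Put $\muu=\mu\otimes\mu$. Let $\pi_N$ be the projector onto the frequencies in the Euclidean ball $\{|n|\le N\}$, and write $u_N=\pi_Nu$. Define
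\begin{gather*}
\wick{u_N^2}=u_N^2-\sum_{|n|\le N}\jb n^{-2},\qquad
M_N(u)=\int_{\T^3}\wick{u_N^2}\,dx,\qquad
H_N(u,w)=\frac\ld2\int_{\T^3}\wick{u_N^2}\,w_N\,dx,\\
\delta_N=\frac{\ld^2}4\sum_{\substack{n_1+n_2+n_3=0\\|n_j|\le N}}\frac1{\jb{n_1}^2\jb{n_2}^2\jb{n_3}^2}\sim\log N .
\end{gather*}
Both the one-sided and the two-sided cutoff appear in \cite{Seong}, so we let $I$ be either $(-\infty,K]$ or $[-K,K]$. The truncated Gibbs measure is
\[
d\rhoo_N=Z_N^{-1}e^{-H_N(u,w)-\delta_N}\ind_{\{M_N(u)\in I\}}\,d\muu(u,w).
\]
We also need the renormalized Hartree energy
\[
R_N(u)=\frac{\ld^2}8\big\|\pi_N\wick{u_N^2}\big\|_{H^{-1}}^2-\delta_N .
\]
The limits $\wick{u^2}$, $M(u)$, and $R(u)$ of $\pi_N\wick{u_N^2}$, $M_N(u)$, and $R_N(u)$ exist under $\mu$; see Lemma \ref{LEM:chaos}.

The critical values are built from two constants. The first comes from the Pekar functional
\[
\cP(f)=\int_{\R^3}|\nabla f|^2\,dx-\iint_{\R^3\times\R^3}\frac{|f(x)|^2|f(x')|^2}{|x-x'|}\,dx\,dx' .
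\]
Define $b>0$ by $\min\{\cP(f):\|f\|_{L^2(\R^3)}=1\}=-b^2/3$. The second comes from the mean-zero part of the Green's function, $G^\circ(x)=\sum_{n\ne0}\jb n^{-2}e^{in\cdot x}$:
\[
a=\lim_{x\to0}\Big(\frac1{|x|}-\frac{G^\circ(x)}{2\pi^2}\Big)
=1+\frac1{2\pi^2}-\frac1{2\pi}\sum_{k\in\Z^3\setminus\{0\}}\frac{e^{-2\pi|k|}}{|k|}.
\]
We set
\begin{equation}\label{crit}
\ld_c=\frac1{\pi^2\sqrt b},\qquad K_c=2\pi^2a\Big(1+\frac1b\Big)-1 .
\end{equation}
The approximate values above come from $b^2/3\approx0.108513$ \cite{Miy}. This numerical value is not used in any proof.

\begin{theorem}\label{THM:main}
Let $\ld\in\R\setminus\{0\}$ and $K>0$.
\begin{itemize}
\item[(i)] \textup{(construction).} Assume \eqref{region}. Then $Z_N\to Z\in(0,\infty)$. For every $\eps>0$, the whole sequence $\{\rhoo_N\}$ converges weakly on $\mathcal C^{-\frac12-\eps}(\T^3)\times\mathcal C^{-\frac12-\eps}(\T^3)$. The limit $\rhoo$ is the image of the probability measure $Z^{-1}e^{R(u)}\ind_{\{M(u)\in I\}}\,d\muu(u,w)$ under the map
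\begin{equation}\label{shift}
(u,w)\longmapsto\Big(u,\ w-\frac\ld2(1-\Delta)^{-1}\wick{u^2}\Big).
\end{equation}
The measures $\rhoo$ and $\muu$ are mutually singular.

\smallskip
\item[(ii)] \textup{(critical coupling, large cutoff).} Let $|\ld|=\ld_c$ and $K>K_c$. Then
\[
\lim_{N\to\infty}\frac{\log Z_N}N=\frac{(K-K_c)^2}{16\pi}.
\]
Under $\rhoo_N$, the field $N^{-1/2}w$ converges in law in $H^{-1}(\T^3)$ to
\[
-\frac\ld2\,\pi^{3/2}\sqrt{K-K_c}\;G^\circ(\,\cdot-y),
\]
where $y$ is uniformly distributed on $\T^3$.

\smallskip
\item[(iii)] \textup{(strong coupling).} Let $|\ld|>\ld_c$. There are $c,C,L>0$ such that $cN^3\le\log Z_N\le CN^3$ for large $N$ and $\rhoo_N(\|\pi_Lw\|_{L^2}\ge cN)\to1$.
\end{itemize}
In cases \textup{(ii)} and \textup{(iii)}, no subsequence of $\{\rhoo_N\}$ converges weakly to a probability measure on $\mathcal D'(\T^3)\times\mathcal D'(\T^3)$.
\end{theorem}

The main theorem of \cite{Seong} gives $\ld_1\ge\ld_0>0$ such that a subsequence converges for $|\ld|<\ld_0$, and no subsequence converges in a certain Besov-type space for $|\ld|>\ld_1$. Theorem \ref{THM:main} closes the gap, including every point with $|\ld|=\ld_c$. It identifies the limit, with an explicit density relative to a purely quadratic shift of $\muu$. Its non-convergence statement holds in any topology in which the Fourier coefficients are continuous. We do not identify the constant in the growth rate in (iii).

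Let us explain the proof. Given $w$, the field $u$ is Gaussian apart from the cutoff. We replace the cutoff by a chemical potential $m^2$, chosen just large enough to make $m^2-\Delta+\ld w$ positive. We then show that the configurations with a given large $m$ contribute at most $\exp(P(m)+O(m^{1/2}))$ to $Z_N$, where $P$ is an explicit cubic polynomial, defined in \eqref{P}. Its $m^3$ coefficient vanishes at $|\ld|=\ld_c$. Its $m^2$ coefficient is then $\frac12(K-K_c)$.

At the critical point, everything therefore depends on the term linear in $m$, and the error must be $o(m)$ in a large deviation estimate of order $m^3$. We achieve this by combining the quantitative stability of the Pekar minimizer with Talagrand's transport inequality. The linear coefficient is a sum of three terms with competing signs, and we see no structural reason for its sign. We prove that it is negative by means of a new moment inequality for the Pekar minimizer (Lemma \ref{LEM:sign}).

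\subsection{Motivation and comments on the literature}

\subsubsection{Focusing Gibbs measures at criticality}
The study of focusing Gibbs measures began with \cite{LRS,BoN,BS}. Few models are understood exactly at their threshold, and the answer depends on the model. Oh, Sosoe, and Tolomeo \cite{OST} proved that the focusing $\Phi^6_1$-measure is normalizable at the critical mass, by an expansion around the soliton manifold. Barashkov, Seong, and Sosoe \cite{BSS} showed that a two-dimensional grand canonical $\Phi^3$-measure is not normalizable at its critical parameter. Divergence rates of truncated partition functions for other focusing models are obtained in \cite{GLLOW}. For the three-dimensional $\Phi^3_3$-measure, Oh, Okamoto, and Tolomeo \cite{OOT2} proved a transition between small and large coupling.

Several ideas below have antecedents. Our lower bound suppresses the Gaussian fluctuations to make room for a concentrated profile, as in \cite{OOT1,OSeT,Seong}. The link between the tail of the lowest eigenvalue of a random Schr\"odinger operator and a soliton problem is familiar from the Anderson Hamiltonian; see \cite{HL}. The transport inequality plays the role that the variational method of Barashkov and Gubinelli \cite{BG} plays in \cite{Seong}. The Pekar functional on a large torus was studied by Feliciangeli and Seiringer \cite{FS}. We need a three-term expansion for a different kernel, and we derive it from the Euclidean stability estimate of \cite{FRS}.

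\subsubsection{Relation with the Hartree $\Phi^4_3$-measure}
The $u$-marginal of $\rhoo$ is the focusing Hartree measure with the Bessel potential of order two and a Wick-ordered mass cutoff. Bourgain \cite{BoH} constructed such measures for potentials of order greater than two. At order two, Oh, Okamoto, and Tolomeo \cite{OOT1} proved normalizability for small coupling and non-normalizability for large coupling. For bounded potentials, L\"u \cite{Lu} recently derived focusing Hartree measures from Bose gases. Theorem \ref{THM:main}\,(i) gives the normalizability of the order-two measure on the whole region \eqref{region}, including the critical point.

\subsection{Organization of the paper}
Section \ref{SEC:not} collects notation and preliminary lemmas. In Section \ref{SEC:con} we estimate the contribution of each scale and prove Theorem \ref{THM:main}\,(i). In Section \ref{SEC:non} we bound the partition function from below and prove the remaining statements.

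\section{Notations and basic lemmas}\label{SEC:not}

By the symmetry $w\mapsto-w$ we assume $\ld>0$. Constants may depend on $\ld$ and $K$, but not on $N$ or $m$. We write $A\les B$ for $A\le CB$, and $A\sim B$ for $A\les B\les A$. On a torus, $|x|$ is the distance from $x$ to $0$. For $m\ge1$ set
\[
\|\phi\|_m^2=\|\nabla\phi\|_{L^2}^2+m^2\|\phi\|_{L^2}^2 .
\]
We use Hardy's inequality in the form
\begin{equation}\label{hardy}
\sup_x\int\frac{g(x')^2}{|x-x'|}\,dx'\les\|g\|_{L^2}\|g\|_{H^1}.
\end{equation}
It holds on $\T^3$, on $\R^3$, and uniformly on cubic tori of side at least $2\pi$ with Lebesgue measure.

\subsection{On lattice sums}
Poisson summation gives
\begin{equation}\label{poisson}
\sum_n\frac{e^{in\cdot x}}{|n|^2+m^2}=2\pi^2\sum_k\frac{e^{-m|x+2\pi k|}}{|x+2\pi k|},\qquad
\sum_n\frac1{(|n|^2+m^2)^2}=\frac{\pi^2}m\sum_ke^{-2\pi m|k|},
\end{equation}
where $n,k\in\Z^3$ and the norms are Euclidean. The terms $k\ne0$ of the first sum add up to an even function that is smooth near $0$. Hence
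\begin{equation}\label{green}
\frac{G^\circ(x)}{2\pi^2}=\frac1{|x|}-a+\frac{|x|}2+O(|x|^2),\qquad x\in\T^3 .
\end{equation}
For $N\le\infty$ put
\[
\Pi_{m,N}(n)=\sum_{|k|,|n-k|\le N}\frac1{(|k|^2+m^2)(|n-k|^2+m^2)},\qquad\Sigma=\sum_{n\ne0}\jb n^{-4}.
\]
Then $\delta_N=\frac{\ld^2}4\sum_{|n|\le N}\jb n^{-2}\Pi_{1,N}(n)$. By Cauchy--Schwarz, \eqref{poisson}, and the standard bound $\Pi_{1,\infty}(n)\les\jb n^{-1}$,
\begin{equation}\label{Pi}
\Pi_{m,N}(n)\le\Pi_{m,\infty}(0)=\frac{\pi^2}m+O(e^{-m}),\qquad\Pi_{m,N}(n)\les\frac1{m+|n|}.
\end{equation}

Let $\mu_{m,N}$ be the law of $\sum_{|n|\le N}(|n|^2+m^2)^{-1/2}g_ne^{in\cdot x}$. Computing mode by mode,
\begin{equation}\label{tilt}
e^{-\frac{m^2-1}2M_N}\,d\mu_{1,N}=e^{\Gamma_N(m)}\,d\mu_{m,N},\qquad
\Gamma_N(m)=\frac12\sum_{|n|\le N}\psi\Big(\frac{m^2-1}{\jb n^2}\Big),
\end{equation}
where $\psi(x)=x-\log(1+x)$. We have $\Gamma_N'(m)=m\,\sigma_{m,N}$, with
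\[
\sigma_{m,N}=\sum_{|n|\le N}\Big(\frac1{\jb n^2}-\frac1{|n|^2+m^2}\Big).
\]
Note that $\sigma_{m,N}\sim m$ for $2\le m\le N$. Letting $x\to0$ in \eqref{poisson} gives $\sigma_{m,\infty}=2\pi^2m+1-2\pi^2a+O(e^{-m})$. Therefore
\begin{equation}\label{Gamma}
\Gamma_N(m)=\frac{2\pi^2}3m^3+\frac{1-2\pi^2a}2m^2-T_N(m)+O(1),
\end{equation}
where $T_N=\Gamma_\infty-\Gamma_N\ge0$. Since $\psi(x)\sim\min(x,x^2)$, $\psi(x)=\frac12x^2+O(x^3)$, and $\sum_{|n|>N}\jb n^{-4}=4\pi N^{-1}+O(N^{-2})$, we get
\begin{equation}\label{T}
T_N(m)\sim\frac{m^4}{N+m}\quad(m\ge2),\qquad T_N(m)=\frac{\pi m^4}N+o(N)\quad(m\les\sqrt N).
\end{equation}

\subsection{The Pekar functional}

\begin{lemma}\label{LEM:pekar}
\textup{(i) (\cite{Lieb}; for the decay see also \cite{MVS})} Under the constraint $\|f\|_{L^2(\R^3)}=1$, the functional $\cP$ has a unique positive radial minimizer $Q$. It is smooth and radially decreasing, and it decays exponentially together with its derivatives. Moreover $\|\nabla Q\|_{L^2}^2=b^2/3$ and
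\[
-\Delta Q+b^2Q=VQ,\qquad V=2|x|^{-1}*Q^2 .
\]

\textup{(ii) (\cite[Lemma 2.6]{FRS}, based on \cite{Len})} For every $f\in H^1(\R^3)$ with $\|f\|_{L^2}=1$,
\[
\cP(f)+\frac{b^2}3\ges\min_{y\in\R^3,\ \vartheta\in\R}\|f-e^{i\vartheta}Q(\,\cdot-y)\|_{H^1}^2 .
\]
\end{lemma}

The normalization in \cite{FRS} differs from ours by a dilation. If $f\ge0$ we may take $\vartheta=0$ in (ii). Indeed, in that case $|f-Q(\,\cdot-y)|\le|f-e^{i\vartheta}Q(\,\cdot-y)|$ pointwise, so that $|1-e^{i\vartheta}|\le2\|f-e^{i\vartheta}Q(\,\cdot-y)\|_{L^2}$. We set
\[
d=\iint_{\R^3\times\R^3}|x-x'|\,Q(x)^2Q(x')^2\,dx\,dx' .
\]

\subsection{Tools from stochastic analysis}

The next lemma is the dual form \cite{BoG} of Talagrand's transport inequality \cite{Tal}.

\begin{lemma}\label{LEM:tal}
Let $\gamma$ be a non-degenerate centered Gaussian measure on a finite-dimensional space $E$, with Cameron--Martin norm $\|\cdot\|_*$. Let $\Phi:E\to[-\infty,\infty)$ be measurable and let $\Xi\in L^1(\gamma)$. If $\Phi(Y+h)\le\Xi(Y)+\frac12\|h\|_*^2$ for all $Y,h\in E$, then $\log\int e^\Phi d\gamma\le\int\Xi\,d\gamma$.
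\end{lemma}

The following facts are standard; compare \cite{OOT1}.

\begin{lemma}\label{LEM:chaos}
For every $\eps>0$, $\pi_N\wick{u_N^2}\to\wick{u^2}$ in $L^2(\mu;H^{-1-\eps})$. Also $M_N\to M$ and $R_N\to R$ in $L^2(\mu)$. The law of $M$ has no atoms, and $\mu(|M|\le K)>0$. Finally, $\|\pi_L\wick{u^2}\|_{H^{-1}}\to\infty$ in $\mu$-probability as $L\to\infty$.
\end{lemma}

\begin{proof}
The first two limits follow from $\E|\ft{\wick{u_N^2}}(n)|^2=2\Pi_{1,N}(n)$, \eqref{Pi}, and dominated convergence. By Wick's theorem, $\|\pi_L\wick{u_N^2}\|_{H^{-1}}^2$ minus its mean is the sum of a fourth and a second order Wiener chaos. Their kernels are truncations of
\[
\frac{\ind_{\{n_1+\dots+n_4=0\}}}{\jb{n_1+n_2}^2\jb{n_1}\jb{n_2}\jb{n_3}\jb{n_4}}
\qquad\text{and}\qquad
\frac4{\jb k^2}\sum_l\frac1{\jb l^2\jb{k+l}^2}.
\]
Both are square summable by \eqref{Pi}. Taking $L=N$ gives the convergence of $R_N$. Taking $N=\infty$ gives the last claim, because the mean is then $\sim\log L$. Finally $M=g_0^2-1+M'$, where $M'$ is centered and independent of $g_0$. So $M$ has no atoms. The event $\{M'\le0\}$ has positive probability, and given such a value of $M'$, so does $\{|M|\le K\}$.
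\end{proof}

For a real trigonometric polynomial $h$ of mean zero, consider the Birman--Schwinger operator and the top of its spectrum,
\[
B_m(h)=(m^2-\Delta)^{-\frac12}h\,(m^2-\Delta)^{-\frac12},\qquad
\Lambda_m(h)=\sup_{\|\phi\|_m=1}\int_{\T^3}h\phi^2\,dx .
\]
We write $\|\cdot\|_{S^p}$ for the Schatten norms, and $\omega(x)=\min(x^2,|x|^3)$.

\begin{lemma}\label{LEM:schatten}
Let $m\ge2$. All functions below are real trigonometric polynomials of mean zero.
\begin{itemize}
\item[(i)] $\|B_m(h)\|_{S^2}^2\les m^{-1}\|h\|_{L^2}^2$, and
\[
\Tr\omega\big(\pi_NB_m(h+h')\pi_N\big)\les\|B_m(h)\|_{S^3}^3+m^{-1}\|h'\|_{L^2}^2 .
\]
\item[(ii)] If $|\ft h(n)|\les m\jb n^{-2}$, then $\|B_m(h)\|_{S^3}\les\log m$.
\item[(iii)] If $Y$ is a centered stationary Gaussian field with $\E|\ft Y(n)|^2\les\jb n^{-2}$, then
\[
\E\|B_m(Y)\|_{\op}^2\les m^{-5/2},\qquad\E\|B_m(Y)\|_{S^3}^3\les1 .
\]
\end{itemize}
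\end{lemma}

\begin{proof}
(i) We have $\|B_m(h)\|_{S^2}^2=\sum_n\Pi_{m,\infty}(n)|\ft h(n)|^2$, and \eqref{Pi} applies. For the second bound, evaluate the trace in an eigenbasis of $\pi_NB_m(h+h')\pi_N$. Then use $\omega(x+x')\le8|x|^3+4|x'|^2$, and the fact that the $\ell^p$-norm of the diagonal of a matrix is at most its $S^p$-norm.

For dyadic $L\ge1$, let $h_L$ be the part of $h$ with frequencies $L/2<|n|\le L$. The integral $\int h_L\phi\phi'\,dx$ vanishes if $\phi$ and $\phi'$ both have frequencies at most $L/4$. Combining this with \eqref{Pi} and $\|B\|_{S^3}^3\le\|B\|_{\op}\|B\|_{S^2}^2$, we get
\begin{equation}\label{dyadic}
\|B_m(h_L)\|_{\op}\les\frac{\|h_L\|_{L^\infty}}{m(m+L)},\qquad
\|B_m(h_L)\|_{S^3}^3\les\frac{\|h_L\|_{L^\infty}\|h_L\|_{L^2}^2}{m(m+L)^2}.
\end{equation}

(ii) Here $\|h_L\|_{L^\infty}\les mL$ and $\|h_L\|_{L^2}^2\les m^2/L$. So $\|B_m(h)\|_{S^3}\les\sum_L(\frac m{m+L})^{2/3}\les\log m$.

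(iii) We have $\E\|Y_L\|_{L^{12}}^{12}\les L^6$. By Bernstein's inequality, $\E\|Y_L\|_{L^\infty}^{12}\les L^9$. By \eqref{dyadic} and Minkowski's inequality,
\[
\big(\E\|B_m(Y)\|_{\op}^2\big)^{\frac12}\les\sum_L\frac{L^{3/4}}{m(m+L)}\les m^{-\frac54},\qquad
\big(\E\|B_m(Y)\|_{S^3}^3\big)^{\frac13}\les\sum_L\Big(\frac{L^{7/4}}{m(m+L)^2}\Big)^{\frac13}\les1 .\qedhere
\]
\end{proof}

\section{Construction of Gibbs measures up to the critical point}\label{SEC:con}

\subsection{Integrating out the Schr\"odinger component}

Let $E_N$ be the space of real trigonometric polynomials with frequencies $0<|n|\le N$. Put
\[
\xi=\ft w(0),\qquad W=-\ld(w_N-\xi)\in E_N .
\]
Under $\mu$ these are independent, and $\xi$ has the standard normal law $\cN$. For a function $\Psi(\xi,W)\ge0$, write
\[
Z_N[\Psi]=\int\Psi\,e^{-H_N-\delta_N}\ind_{\{M_N\in I\}}\,d\muu .
\]
We use the same notation for events. We call $w$ \emph{$m$-admissible} if
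\[
\Lambda_m(W)\le1-m^{-3}\qquad\text{and}\qquad\ld\xi\le m^2-1 .
\]
For large $m$, let $\gamma_m$ be the centered Gaussian measure on $E_N$ with Cameron--Martin norm
\[
\|h\|_*^2=\sum_{0<|n|\le N}\frac{|\ft h(n)|^2}{\ld^2c_m(n)},\qquad
c_m(n)=\Big(\jb n^2-\frac{\ld^2}2\Pi_{m,N}(n)\Big)^{-1}.
\]
By \eqref{Pi}, we have $\|h\|_*\sim\|h\|_{H^1}$ and
\begin{equation}\label{cm}
0\le c_m(n)-\jb n^{-2}\le\frac{\ld^2\pi^2}{2m}\Big(1+\frac Cm\Big)\jb n^{-4}.
\end{equation}

\begin{lemma}\label{LEM:intu}
There are $m_0,C_1,\kappa_0>0$ such that the following holds for $m\ge m_0$, with
\[
\Phi_m(W)=C_1\log m\,\Tr\omega\big(\pi_NB_m(W)\pi_N\big).
\]
If $\Psi\ge0$ vanishes unless $w$ is $m$-admissible, then
\begin{equation}\label{intu}
Z_N[\Psi]\les e^{\Gamma_N(m)+\frac K2m^2}\iint\Psi\,e^{-\frac{\ld K}2\xi+\Phi_m(W)}\,d\gamma_m(W)\,d\cN(\xi).
\end{equation}
Moreover,
\begin{equation}\label{crude}
\int e^{2\Phi_m(W)+2\kappa_0\|W\|_{H^{-1}}^2}\,d\gamma_m(W)\le m^C .
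\end{equation}
\end{lemma}

\begin{proof}
Since $W$ has mean zero, $-H_N=\frac12\int Wu_N^2\,dx-\frac\ld2\xi M_N$. If $M_N\le K$ and $\ld\xi\le m^2-1$, then
\[
-\frac\ld2\xi M_N\le-\frac{\ld K}2\xi+\frac{m^2-1}2(K-M_N).
\]
We insert this bound, drop the cutoff, and use \eqref{tilt}. The integral over $u$ becomes
\[
\int e^{\frac12\int Wu^2dx}\,d\mu_{m,N}(u)=\det(1-B)^{-\frac12},\qquad B=\pi_NB_m(W)\pi_N .
\]
Here $\Tr B=0$ and $\Tr B^2=\sum_n\Pi_{m,N}(n)|\ft W(n)|^2$. Every eigenvalue $x$ of $B$ is at most $1-m^{-3}$, and for such $x$,
\[
-\log(1-x)\le x+\tfrac12x^2+2C_1\log m\;\omega(x).
\]
Hence $\det(1-B)^{-1/2}\le\exp(\frac14\Tr B^2+\Phi_m(W))$.

The law of $W$ multiplied by $\exp(\frac14\Tr B^2)$ equals $\gamma_m$ multiplied by $\prod_{0<|n|\le N}(1-x_n)^{-1/2}$, where $x_n=\frac{\ld^2}2\jb n^{-2}\Pi_{m,N}(n)\le\frac12$. Since $\sum x_n^2\les1$ and $\Pi_{m,N}\le\Pi_{1,N}$, this product is $\les e^{\frac12\sum x_n}\le e^{\delta_N}$. This proves \eqref{intu}.

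By Lemma \ref{LEM:schatten}\,(i), for $m$ large and $\kappa_0$ small,
\begin{equation}\label{crudept}
2\Phi_m(Y+h)+2\kappa_0\|Y+h\|_{H^{-1}}^2\le C\log m\,\|B_m(Y)\|_{S^3}^3+C\|Y\|_{H^{-1}}^2+\tfrac12\|h\|_*^2 .
\end{equation}
Now \eqref{crude} follows from Lemma \ref{LEM:tal} and Lemma \ref{LEM:schatten}\,(iii).
\end{proof}

\subsection{The contribution of a single scale}

Let $m_j=j^{1/3}$, and fix a large integer $j_0$. Let $J=J(w)$ be the least $j\ge j_0$ for which $w$ is $m_j$-admissible. It is finite, because $\Lambda_m(W)\le m^{-2}\|W\|_{L^\infty}$. With $\theta=\ld_c^2/\ld^2$, define
\begin{equation}\label{P}
P(m)=\frac{2\pi^2}3(1-\theta)m^3+\frac12\Big(K+1-2\pi^2a\Big(1+\frac\theta b\Big)\Big)m^2
-\frac{\pi^2\theta}{b^2}\Big(a^2-\frac{b^2d}2-\frac\Sigma{4\pi^4\theta}\Big)m .
\end{equation}
In Section \ref{SEC:non} we will need to know the shape of $W$. We therefore keep track of
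\[
\Upsilon_m(W)=\inf_{y\in\T^3}\Big\|W-\frac{\al(m)}{\pi^2}\,\pi_NG^\circ(\,\cdot-y)\Big\|_{H^{-1}}^2,\qquad
\al(m)=\frac mb+\frac a{b^2}.
\]

\begin{proposition}\label{PROP:scale}
Let $\ld,K>0$. There are $\kappa,C>0$ such that, for all $N$, all $j\ge j_0$, and $m=m_j$,
\[
Z_N\big[e^{\kappa(\xi^2+\Upsilon_m(W))}\ind_{\{J=j\}}\big]\le\exp\big(P(m)-T_N(m)+Cm^{1/2}\big).
\]
\end{proposition}

The proof rests on a deterministic lemma, proved in Subsection \ref{SUB:aux}. Fix a smooth radial function $0\le\chi\le1$ on $\R^3$ that equals $1$ on $\{|x|\le\frac14\}$ and vanishes on $\{|x|\ge\frac12\}$. For large $\al$, let $Q^\al$ be $\chi(\cdot/\al)Q$, normalized in $L^2(\R^3)$. On $\T^3$ define
\[
\phi_y(x)=(2\pi\al)^{3/2}Q^\al(\al(x-y)).
\]
Then $\|\phi_y\|_{L^2}=1$ and $\|\phi_y\|_{H^k}\les\al^k$ for $k\le3$. Define also
\[
D(\phi)=\sum_{n\ne0}\frac{|\ft{\phi^2}(n)|^2}{\jb n^2},\qquad
\cE_\al(\phi)=\|\nabla\phi\|_{L^2}^2-\frac\al{2\pi^2}D(\phi),\qquad
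e(\al)=-\frac{b^2}3\al^2+a\al-\frac d2 .
\]

\begin{lemma}\label{LEM:torus}
For large $\al$ we have $\cE_\al(\phi_0)=e(\al)+O(\al^{-1})$. Moreover, for every $\phi\in H^1(\T^3)$ with $\phi\ge0$ and $\|\phi\|_{L^2}=1$, there is $y\in\T^3$ such that
\[
\cE_\al(\phi)\ge e(\al)-C\al^{-1}+c\|\phi-\phi_y\|_\al^2 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:scale}]
Put $\al=\al(m)$ and $s=\al/(\pi^2\ld^2)$, so that $\al\sim s\sim m$. Define
\[
\cI(m)=s\big(m^2+e(\al)\big)-\frac{\Sigma\al^2}{4\pi^2m}.
\]
Direct expansion gives
\[
\al\big(m^2+e(\al)\big)=\frac{2m^3}{3b}+\frac{am^2}{b^2}+\Big(\frac{a^2}{b^3}-\frac d{2b}\Big)m+O(1).
\]
Since $(\pi^2\ld^2)^{-1}=\pi^2b\theta$, it follows from \eqref{Gamma} that
\begin{equation}\label{PI}
\Gamma_N(m)+\tfrac K2m^2-\cI(m)=P(m)-T_N(m)+O(1).
\end{equation}
We take $\kappa\le\min(\kappa_0,\frac14)$. Since $\Upsilon_m(W)\le2\|W\|_{H^{-1}}^2+Cm^2$, \eqref{crude} gives
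\begin{equation}\label{crude2}
\int e^{\Phi_m+\kappa\Upsilon_m}\,d\gamma_m\le e^{Cm^2}.
\end{equation}
Together with \eqref{intu}, this settles the case $j=j_0$. From now on $j>j_0$.

\smallskip\noindent
\textbf{Step 1: localization.} On $\{J=j\}$, the field $w$ is $m$-admissible but not $m_{j-1}$-admissible. The event $\{\ld\xi>m_{j-1}^2-1\}$ contributes at most $e^{-cm^4+Cm^2}\le e^{-\cI(m)}$ to the double integral in \eqref{intu}, by \eqref{crude2}. Outside this event, $\Lambda_{m_{j-1}}(W)>1-\frac1{j-1}$. We have $\|\phi\|_{m_{j-1}}^2\ge\frac{j-1}j\|\phi\|_m^2$, and we may replace $\phi$ by $|\phi|$. So there is $\phi\ge0$ with $\|\phi\|_{L^2}=1$ and
\begin{equation}\label{eig}
\int W\phi^2\,dx>(1-2m^{-3})\|\phi\|_m^2 .
\end{equation}
Let $\mathcal Y$ be an $m^{-3}$-net of $\T^3$ with $O(m^9)$ points. Since $\|\phi_y-\phi_{y'}\|_m\les m^2|y-y'|$, Lemma \ref{LEM:torus} gives $y\in\mathcal Y$ with
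\begin{equation}\label{stab}
\cE_\al(\phi)\ge e(\al)-Cm^{-1}+c_0\|\phi-\phi_y\|_m^2,
\end{equation}
where $c_0>0$ is a fixed constant. Let $A_y$ be the set of $W\in E_N$ for which some $\phi\ge0$ with $\|\phi\|_{L^2}=1$ satisfies both \eqref{eig} and \eqref{stab}. This set is open. By \eqref{intu} and \eqref{PI}, it suffices to prove, for each $y\in\mathcal Y$,
\begin{equation}\label{goal}
\log\int_{A_y}e^{\Phi_m+\kappa\Upsilon_m}\,d\gamma_m\le-\cI(m)+Cm^{1/2}.
\end{equation}

\smallskip\noindent
\textbf{Step 2: a pointwise bound.} For $Y\in E_N$ write $\beta=\|B_m(Y)\|_{\op}$ and
\[
\Xi(Y)=-\cI(m)+s\int Y\phi_y^2\,dx+C_2\Big(m^3\beta^2+\log m\,\|B_m(Y)\|_{S^3}^3+\|Y\|_{H^{-1}}^2+\log^4m\Big).
\]
We claim that, for $C_2$ large and $\kappa$ small,
\begin{equation}\label{claim}
\Phi_m(W)+\kappa\Upsilon_m(W)\le\Xi(Y)+\tfrac12\|h\|_*^2\qquad\text{whenever }W=Y+h\in A_y .
\end{equation}
The term of $\Xi$ that is linear in $Y$ has mean zero. Hence $\int\Xi\,d\gamma_m\le-\cI(m)+Cm^{1/2}$ by Lemma \ref{LEM:schatten}\,(iii). So \eqref{goal} follows from \eqref{claim} and Lemma \ref{LEM:tal}, applied to the function that equals $\Phi_m+\kappa\Upsilon_m$ on $A_y$ and $-\infty$ elsewhere.

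Suppose first that $\beta>c_0/4$. Then
\[
|\cI(m)|+s\Big|\int Y\phi_y^2\,dx\Big|+m^2\les m^3(1+\beta)\les m^3\beta^2,
\]
and \eqref{claim} follows from \eqref{crudept}.

Now let $\beta\le c_0/4$. Take $\phi$ as in the definition of $A_y$, and put $r=\|\phi-\phi_y\|_m$. Define $h_\phi\in E_N$ by $\ft{h_\phi}(n)=s\ld^2c_m(n)\ft{\phi^2}(n)$. Completing the square, and using \eqref{cm} and $|\ft{\phi^2}(n)|\le1$, we get
\begin{align*}
\tfrac12\|h\|_*^2-\tfrac12\|h-h_\phi\|_*^2
&=s\int h\phi^2\,dx-\frac{s^2\ld^2}2\sum_{0<|n|\le N}c_m(n)|\ft{\phi^2}(n)|^2\\
&\ge s\Big(\int h\phi^2\,dx-\frac\al{2\pi^2}D(\phi)\Big)-\frac{\Sigma\al^2}{4\pi^2m}-C .
\end{align*}
Next, $|\int Y(\phi-\phi_y)(\phi+\phi_y)\,dx|\le\beta r(r+Cm)$ and $\|\phi\|_m^2\le2r^2+Cm^2$. Hence, by \eqref{eig},
\[
\int h\phi^2\,dx\ge m^2+\|\nabla\phi\|_{L^2}^2-\int Y\phi_y^2\,dx-(\beta+4m^{-3})r^2-C\beta mr-Cm^{-1}.
\]
We combine the last two displays with \eqref{stab} and Young's inequality to obtain
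\begin{equation}\label{cost}
\tfrac12\|h\|_*^2\ge\cI(m)-s\int Y\phi_y^2\,dx+\tfrac12\|h-h_\phi\|_*^2+\tfrac{c_0}2sr^2-C(1+m^3\beta^2).
\end{equation}

It remains to bound the left side of \eqref{claim}. Write $W=(Y+h_\phi)+(h-h_\phi)$. Parts (i) and (ii) of Lemma \ref{LEM:schatten} give
\[
\Phi_m(W)\les\log m\,\|B_m(Y)\|_{S^3}^3+\log^4m+\frac{\log m}m\|h-h_\phi\|_*^2 .
\]
Also,
\[
|\ft{\phi^2}(n)-e^{-in\cdot y}|\le2\|\phi-\phi_y\|_{L^2}+|n|\int|x-y|\,\phi_y^2\,dx\les\frac{r+|n|}m .
\]
With \eqref{cm}, this yields
\[
\Big\|h_\phi-\frac\al{\pi^2}\pi_NG^\circ(\,\cdot-y)\Big\|_{H^{-1}}^2\les\sum_n\frac{r^2+\jb n^2}{\jb n^6}\les1+r^2 .
\]
Hence $\Upsilon_m(W)\les\|Y\|_{H^{-1}}^2+\|h-h_\phi\|_*^2+1+r^2$. For $\kappa$ small and $m$ large, the terms containing $\|h-h_\phi\|_*^2$ and $r^2$ are absorbed by the corresponding terms of \eqref{cost}. This proves \eqref{claim}.
\end{proof}

\subsection{Uniform integrability and convergence}

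At the critical point, the sign of the last coefficient in \eqref{P} is given by the following lemma, also proved in Subsection \ref{SUB:aux}.

\begin{lemma}\label{LEM:sign}
We have $\frac12b^2d\le\frac{1944}{1813}<1.0723$ and $a^2-\frac\Sigma{4\pi^4}>1.0749$.
\end{lemma}

Assume \eqref{region}. If $\ld<\ld_c$, the cubic coefficient of $P$ is negative. If $\ld=\ld_c$, it vanishes, and the quadratic coefficient is $\frac12(K-K_c)\le0$. In that case the linear coefficient is negative by Lemma \ref{LEM:sign}. So $P(m)\le-cm$ for large $m$, and Proposition \ref{PROP:scale} gives
\begin{equation}\label{tail}
\sup_NZ_N[J=j]\les e^{-cj^{1/3}} .
\end{equation}

We now integrate out $w$ instead of $u$. This Gaussian integral shows that
\begin{equation}\label{FN}
F_N(u):=\int e^{-H_N-\delta_N}\ind_{\{M_N\in I\}}\,d\mu(w)=e^{R_N(u)}\ind_{\{M_N(u)\in I\}} .
\end{equation}
It also shows that $\rhoo_N$ is the image of $Z_N^{-1}F_N(u)\,d\muu(u,w)$ under
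\begin{equation}\label{shiftN}
(u,w)\longmapsto\Big(u,\ w-\frac\ld2(1-\Delta)^{-1}\pi_N\wick{u_N^2}\Big).
\end{equation}
Both facts hold for all $\ld$ and $K$.

\begin{proposition}\label{PROP:UI}
Under \eqref{region}, the family $\{F_N\}$ is uniformly integrable with respect to $\mu$.
\end{proposition}

\begin{proof}
For large $L$ let $\cG_L=\{w:\Lambda_L(W)\le\frac14,\ \ld|\xi|\le L\}$. Write $F_N=F_N'+F_N''$, where $F_N'$ is the part of the integral in \eqref{FN} that comes from $\cG_L$.

We express $(F_N')^2$ as an integral over two independent copies $w,w'\in\cG_L$. The field $\widetilde w=(w+w')/\sqrt2$ has law $\mu$. The exponent $-H_N(u,w)-H_N(u,w')-2\delta_N$ is that of the model with coupling $\sqrt2\ld$, evaluated at $(u,\widetilde w)$. Since $\Lambda_L(W+W')\le\frac12$ and $\ld(\xi+\xi')\le2L$, the field $\widetilde w$ is $L$-admissible for that model. Lemma \ref{LEM:intu} holds for every coupling, so
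\[
\sup_N\|F_N'\|_{L^2(\mu)}<\infty\qquad\text{for each large }L .
\]

Next, $\|F_N''\|_{L^1(\mu)}=Z_N[\cG_L^c]$. By Lemma \ref{LEM:schatten}\,(iii) and Chebyshev's inequality, $\cG_L^c$ has probability $O(L^{-2})$ under $\cN\otimes\gamma_{m_j}$. By \eqref{intu}, \eqref{crude}, and Cauchy--Schwarz,
\[
Z_N[\cG_L^c\cap\{J=j\}]\le C_jL^{-1}.
\]
With \eqref{tail}, this gives $\sup_N\|F_N''\|_{L^1(\mu)}\to0$ as $L\to\infty$. The two bounds together imply uniform integrability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(i)}]
By Lemma \ref{LEM:chaos}, $F_N\to F:=e^R\ind_{\{M\in I\}}$ in $\mu$-probability, and $\int F\,d\mu>0$. By Proposition \ref{PROP:UI}, the convergence holds in $L^1(\mu)$. In particular $Z_N\to Z=\int F\,d\mu\in(0,\infty)$. By Lemma \ref{LEM:chaos} and the embedding $H^{1-\eps}\subset\mathcal C^{-\frac12-\eps}$, the maps \eqref{shiftN} converge to \eqref{shift} in $\muu$-probability. The weak convergence $\rhoo_N\to\rhoo$ follows.

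For the singularity, put $q_L=\|\pi_L\wick{u^2}\|_{H^{-1}}^2$ and $X_L=q_L^{-1}\int w\,\pi_L\wick{u^2}\,dx$. Given $u$, the variable $X_L$ is Gaussian with variance $q_L^{-1}$. Its conditional mean is $0$ under $\muu$ and $-\ld/2$ under $\rhoo$. By Lemma \ref{LEM:chaos}, $q_L\to\infty$ in probability under both measures. So along a subsequence, $X_L\to0$ almost surely under $\muu$, and $X_L\to-\ld/2$ almost surely under $\rhoo$.
\end{proof}

\subsection{Proofs of the auxiliary lemmas}\label{SUB:aux}

\begin{proof}[Proof of Lemma \ref{LEM:torus}]
Let $\T_\al=(\R/2\pi\al\Z)^3$, with Lebesgue measure, and write $\phi(x)=(2\pi\al)^{3/2}f(\al x)$. Then $\|f\|_{L^2(\T_\al)}=1$. For $y\in\T_\al$ let $f_y=Q^\al(\,\cdot-y)$. Let $\cP_\al$ be defined as $\cP$, but on $\T_\al$ and with the torus distance. By \eqref{green},
\begin{equation}\label{rescale}
\cE_\al(\phi)=\al^2\cP_\al(f)+a\al-\iint\ell(x-x')f(x)^2f(x')^2\,dx\,dx',
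\end{equation}
where $\ell(x)=\frac12|x|+O(|x|^2/\al)$. In particular $|\ell(x)|\les|x|\les\al$. For $f=f_0$, the exponential decay of $Q$ gives $\cP_\al(f_0)=-\frac{b^2}3+O(e^{-c\al})$, and the last integral is $\frac d2+O(\al^{-1})$. This proves the first assertion.

For general $f$, let $r=\min_y\|f-f_y\|_{H^1}$. After a translation, the minimum is attained at $y=0$. It suffices to prove
\begin{align}
\iint\ell\,f^2f^2&\le\tfrac d2+C(\al^{-1}+r+\al r^2),\label{ell}\\
\cP_\al(f)&\ge-\tfrac{b^2}3+cr^2-Ce^{-c\al}.\label{Pal}
\end{align}
Indeed, $C(r+\al r^2)\le\frac c2\al^2r^2+C\al^{-2}$ for large $\al$, and $\|\phi-\phi_0\|_\al=\al r$.

For \eqref{ell}, write $f=f_0+\eta$ and $p=f^2-f_0^2=2f_0\eta+\eta^2$, so that $\|p\|_{L^1}\le2r$. We have $|\ell*f_0^2|(x)\les1+|x|\les\al$. Hence
\[
\Big|\int(\ell*f_0^2)\,p\Big|\les r+\al r^2,\qquad\Big|\iint\ell\,p\,p\Big|\les\al r^2,
\]
and \eqref{ell} follows.

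We turn to \eqref{Pal}. By \eqref{hardy}, $\cP_\al(f)\ge\frac12\|f\|_{H^1}^2-C$. So we may assume $\|f\|_{H^1}\les1$, and then $r\les1$. We cut the torus open at a place where $f$ is small. For $z\in[0,\al]$, consider the fundamental cube $\mathcal K_z=(z,z,z)+[-\pi\al,\pi\al]^3$. Let $\Omega_z\subset\T_\al$ be the set of points within distance $2\sqrt\al$ of its boundary. Each point lies in $\Omega_z$ only for a set of $z$ of measure $O(\sqrt\al)$, and $f_0$ vanishes on $\Omega_z$. By averaging, there is $z$ with
\[
\|f\|_{H^1(\Omega_z)}^2\les\al^{-1/2}r^2 .
\]
Choose $0\le\zeta\le1$ with $|\nabla\zeta|\le1$, equal to $1$ outside $\Omega_z$ and to $0$ within distance $\sqrt\al$ of the boundary. Let $g=\zeta f$. We regard $g$ also as a function on $\R^3$ supported in $\mathcal K_z$. Then, using \eqref{hardy} for the Coulomb term,
\[
1-\|g\|_{L^2}^2+\|f-g\|_{H^1(\T_\al)}^2+|\cP_\al(g)-\cP_\al(f)|\les\al^{-1/2}r^2 .
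\]

Suppose that two points in the support of $g$ have different torus and Euclidean distances. Then their torus distance is at least $2\sqrt\al$, and at least one of them lies outside the support of $f_0$. Outside that support, $g^2$ has mass at most $r^2$. Hence $\cP(g)\le\cP_\al(g)+\al^{-1/2}r^2$.

Let $\widetilde g=g/\|g\|_{L^2}$. Lemma \ref{LEM:pekar}\,(ii) now gives $y'\in\R^3$ with
\[
c\|\widetilde g-Q(\,\cdot-y')\|_{H^1(\R^3)}^2\le\cP_\al(f)+\tfrac{b^2}3+C\al^{-1/2}r^2 .
\]
Replacing $Q$ by $Q^\al$ costs $O(e^{-c\al})$. The function $\widetilde g-Q^\al(\,\cdot-y')$ is supported in the union of two fundamental cubes, so periodization increases its $H^1$-norm by at most a factor $2$. Therefore
\[
r^2\le\|f-f_{y'}\|_{H^1}^2\le C\Big(\cP_\al(f)+\tfrac{b^2}3\Big)+C\al^{-1/2}r^2+Ce^{-c\al}.
\]
For large $\al$ this gives \eqref{Pal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:sign}]
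Let $X,X'$ be independent with density $Q^2$, so that $d=\E|X-X'|$. Let $r_+$ and $r_-$ be the larger and the smaller of $|X|$ and $|X'|$. Put
\[
v=\E|X|^2,\qquad p=\E\big[r_-^2/r_+\big].
\]
Given the two radii, the angular averages of $|X-X'|^{-1}$, $|X-X'|$, and $X\cdot X'/|X-X'|$ are
\begin{equation}\label{angular}
\frac1{r_+},\qquad r_++\frac{r_-^2}{3r_+},\qquad\frac{r_-^2}{3r_+},
\end{equation}
respectively. In particular $d=\E r_++p/3$.

\smallskip\noindent
\textbf{Step 1: a virial identity.} Let $U(r)=\sqrt{4\pi}\,rQ(r)$ and $\mathsf m(r)=\int_0^rU^2$. Then $|X|$ has density $U^2=\mathsf m'$, and $r_+$ has density $2\mathsf m\mathsf m'$. We have $U''=(b^2-V)U$ and, by Newton's theorem, $V'=-2\mathsf m/r^2$. The function $\mathsf e=(U')^2-(b^2-V)U^2$ therefore satisfies $\mathsf e'=-2\mathsf m\mathsf m'/r^2$. Hence
\[
\int_0^\infty r^2\mathsf e\,dr=\tfrac13\E r_+,\qquad
\int_0^\infty r^2VU^2\,dr=2\E\frac{|X|^2}{r_+}=\E r_++p .
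\]
Integrating the identity $(U^2)''=2\mathsf e+4(b^2-V)U^2$ against $r^2$, we get
\[
2=\tfrac23\E r_++4b^2v-4(\E r_++p).
\]
Equivalently,
\begin{equation}\label{virial}
4b^2v=2+\tfrac{10}3d+\tfrac{26}9p .
\end{equation}

\smallskip\noindent
\textbf{Step 2: the second variation.} Since $Q$ is a minimizer, every real $\eta\in H^1$ orthogonal to $Q$ satisfies
\[
\big\langle\eta,(-\Delta+b^2-V)\eta\big\rangle\ge4\iint\frac{(Q\eta)(x)\,(Q\eta)(x')}{|x-x'|}\,dx\,dx' .
\]
For $\eta=x_iQ$, the left side equals $\int|\nabla x_i|^2Q^2=1$. Summing over $i$ and using \eqref{angular} gives $3\ge\frac43p$, that is, $p\le\frac94$. So \eqref{virial} yields $4b^2v\le\frac{17}2+\frac{10}3d$.

The uncertainty principle $v\|\nabla Q\|_{L^2}^2\ge\frac94$ reads $4b^2v\ge27$. Hence $\frac{17}2\le\frac{17}{54}\cdot4b^2v$, and we conclude that
\begin{equation}\label{vd}
b^2v\le\tfrac{45}{37}\,d .
\end{equation}

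\smallskip\noindent
\textbf{Step 3: comparison with a ball.} Since $Q^2$ is radially decreasing, $X$ has the law of $\tau S$, where $S$ is uniform in the unit ball and $\tau\ge0$ is independent of $S$. Put $\tau_0^2=\E\tau^2=\frac53v$. Let $S',S''$ be further independent copies of $S$. The Euclidean distance is of negative type, as one sees from the formula $|x|=c\int(1-\cos k\cdot x)|k|^{-4}\,dk$. Therefore
\[
d\le2\,\E|\tau S-\tau_0S'|-\tau_0\,\E|S'-S''| .
\]
By \eqref{angular}, the mean distance between two concentric spheres of radii $r$ and $r'$ is $r'+\frac{r^2}{3r'}$ for $r\le r'$, and $r+\frac{r'^2}{3r}$ for $r\ge r'$. This is a concave function of $r^2$. By Jensen's inequality, $\E|\tau S-\tau_0S'|\le\tau_0\E|S-S'|$. Again by \eqref{angular}, $\E|S-S'|=\frac{36}{35}$. Thus $d\le\frac{36}{35}\tau_0$, that is, $d^2\le\frac{432}{245}v$. Combining this with \eqref{vd},
\[
\frac{b^2d}2\le\frac12\cdot\frac{432}{245}\cdot\frac{45}{37}=\frac{1944}{1813}.
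\]

\smallskip\noindent
\textbf{Step 4: the lattice constants.} Grouping the points $k$ according to $\max_i|k_i|$, we find
\[
\sum_{k\ne0}e^{-2\pi|k|}\le6e^{-2\pi}+20e^{-2\sqrt2\pi}+\sum_{j\ge2}(24j^2+2)e^{-2\pi j}<0.0113+0.0028+0.0004<0.015 .
\]
Hence $a>1+\frac1{2\pi^2}-\frac{0.015}{2\pi}>1.048$. By \eqref{poisson}, $\Sigma<1.015\pi^2-1<9.1$. Since $4\pi^4>389$, we obtain $a^2-\frac\Sigma{4\pi^4}>1.0983-0.0234=1.0749$.
\end{proof}

\section{Non-construction of Gibbs measures beyond the critical point}\label{SEC:non}

\subsection{A lower bound on the partition function}

The following bound matches Proposition \ref{PROP:scale} to order $m^2$.

\begin{proposition}\label{PROP:lower}
Let $\ld,K>0$ and $0<\eps<K/2$. There are $m_*,\eta_0,C>0$ such that, for $m_*\le m\le\eta_0N$,
\[
\log Z_N\ge P(m)-T_N(m)-\eps m^2-C\big(m^{3/2}+m^5N^{-2}+\log N\big).
\]
\end{proposition}

\begin{proof}
Put $S=\sigma_{m,N}+K-\eps$ and $\al=\pi^2\ld^2S/2$, so that $S\sim\al\sim m$. With $\phi_0$ defined for this $\al$, let
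\[
\phi=\frac{\pi_N\phi_0}{\|\pi_N\phi_0\|_{L^2}},\qquad\varphi=\sqrt S\,\phi .
\]
Let $D_N$ be the part of the sum $D$ with $|n|\le N$. From $\|\phi_0\|_{H^3}\les\al^3$ we get $\|\phi-\phi_0\|_\al\les\al^3N^{-2}$. By \eqref{green} and \eqref{hardy}, $|D(\phi)-D(\phi_0)|\les\al^3N^{-2}$. Also $D(\phi)-D_N(\phi)\le N^{-2}\|\phi\|_{L^4}^4\les\al^3N^{-2}$. By the first assertion of Lemma \ref{LEM:torus},
\begin{equation}\label{energy}
\begin{aligned}
\frac12\|\varphi\|_m^2-\frac{\ld^2}8D_N(\varphi)
&\le\frac1{\pi^2\ld^2}\Big(\al m^2-\frac{b^2}3\al^3+a\al^2\Big)+C(m+m^5N^{-2})\\
&\le\frac1{\pi^2\ld^2}\Big(\frac{2m^3}{3b}+\frac{am^2}{b^2}\Big)+C(m+m^5N^{-2}).
\end{aligned}
\end{equation}
In the last step we maximized the cubic over $\al\ge0$.

Let $v$ have law $\mu_{m,N}$, and let $\langle\cdot,\cdot\rangle_m$ be the inner product of $\|\cdot\|_m$. By \eqref{FN}, \eqref{tilt}, and the Cameron--Martin formula,
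\begin{equation}\label{CM}
Z_N=e^{\Gamma_N(m)-\frac12\|\varphi\|_m^2}\,
\E\Big[e^{R_N(v+\varphi)+\frac{m^2-1}2M_N(v+\varphi)-\langle\varphi,v\rangle_m}\ind_{\{M_N(v+\varphi)\in I\}}\Big].
\end{equation}
The variable $M_N(v+\varphi)$ has mean $S-\sigma_{m,N}=K-\eps$. Its variance is at most $2\Pi_{m,N}(0)+4Sm^{-2}\les m^{-1}$. So it lies in $[K-2\eps,K]\subset I$ with probability at least $\frac34$.

Put $\Psi=\pi_NG^\circ*\varphi^2$. Dropping the zero mode in $R_N$ and using convexity,
\[
R_N(v+\varphi)-\langle\varphi,v\rangle_m\ge\frac{\ld^2}8D_N(\varphi)-\delta_N+X,\qquad
X=\frac{\ld^2}4\int\Psi(2\varphi v+v^2)\,dx-\langle\varphi,v\rangle_m .
\]
Since $\Psi$ has mean zero, $X$ is centered. By \eqref{hardy}, $\|\Psi\|_{H^1}^2=D_N(\varphi)\les m^3$, and by Sobolev's inequality, $\|\varphi\|_{L^3}^2\les m^2$. Hence, by Lemma \ref{LEM:schatten}\,(i),
\[
\E X^2\les m^{-2}\|\Psi\|_{L^6}^2\|\varphi\|_{L^3}^2+m^{-1}\|\Psi\|_{L^2}^2+\|\varphi\|_m^2\les m^3 .
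\]
So $X\ge-Cm^{3/2}$ with probability at least $\frac34$. We restrict the expectation in \eqref{CM} to the intersection of the two events. The result then follows from \eqref{Gamma}, \eqref{energy}, and $\delta_N\les\log N$.
\end{proof}

\subsection{Blow-up at the critical coupling}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(ii)}]
Here $P(m)=\frac12(K-K_c)m^2+O(m)$. By \eqref{T},
\[
P(x\sqrt N)-T_N(x\sqrt N)=Ng(x)+o(N),\qquad g(x)=\frac{K-K_c}2x^2-\pi x^4,
\]
uniformly for bounded $x$. On $[0,\infty)$, the function $g$ has the unique maximum point
\[
x_*=\sqrt{\frac{K-K_c}{4\pi}},\qquad\text{with}\qquad g(x_*)=\frac{(K-K_c)^2}{16\pi}.
\]
We apply Proposition \ref{PROP:lower} with $m=x_*\sqrt N$ and then let $\eps\to0$. This gives $\log Z_N\ge Ng(x_*)-o(N)$.

For the upper bound, we sum Proposition \ref{PROP:scale} over $j$. If $A$ and $N$ are large, then by \eqref{T} each term with $m_j\ge A\sqrt N$ is at most $e^{-m_j^2}$. There are $O(N^{3/2})$ other terms. Hence $\log Z_N=Ng(x_*)+o(N)$.

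The same summation shows that, for each $\eps>0$, the event
\[
\big\{|N^{-1/2}m_J-x_*|>\eps\big\}\cup\big\{\xi^2+\Upsilon_{m_J}(W)>\eps N\big\}
\]
contributes at most $e^{N(g(x_*)-c_\eps)}$ to $Z_N$ for large $N$, with some $c_\eps>0$. So its $\rhoo_N$-probability tends to $0$.

Now $w=\xi-W/\ld+(w-w_N)$, and the last term has the same law as under $\mu$. Also $\al(m)/(\pi^2\ld)=\pi^2\ld m+O(1)$ when $\ld=\ld_c$. Therefore the $H^{-1}$-distance from $N^{-1/2}w$ to the compact set
\[
\big\{-\pi^2\ld x_*\,G^\circ(\,\cdot-y):y\in\T^3\big\}
\]
tends to $0$ in probability. The laws of $N^{-1/2}w$ are thus tight, and every limit is carried by this set. Since $\rhoo_N$ is translation invariant, $y$ is uniformly distributed under every limit. Finally, $\pi^2x_*=\frac12\pi^{3/2}\sqrt{K-K_c}$.
\end{proof}

\subsection{Non-convergence of the truncated Gibbs measures}

\begin{proof}[Proof of Theorem \ref{THM:main}\,\textup{(iii)}]
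Now $\theta<1$. We take $m=\eta N$ in Proposition \ref{PROP:lower} and use \eqref{T}. This gives
\[
\log Z_N\ge\Big(\frac{2\pi^2}3(1-\theta)-C\eta\Big)\eta^3N^3-O(N^2)\ge c_1N^3
\]
for some $c_1>0$, if $\eta$ is small and $N$ is large. Put $q=u_N^2\ge0$. On the support of the cutoff, $|\ft q(n)|\le\ft q(0)\les N$ for all $n$. Hence $R_N\les N^3$ there, and so $\log Z_N\les N^3$.

By \eqref{FN}, $\rhoo_N(R_N\le\frac12c_1N^3)\le e^{-c_1N^3/2}$. Thus, with probability tending to $1$,
\begin{equation}\label{big}
\sum_{|n|\le N}\jb n^{-2}|\ft q(n)|^2\ges N^3 .
\end{equation}
We show that \eqref{big} forces the low modes of $q$ to be large. By Poisson summation,
\[
\Theta(\tau):=\tau^{3/2}\sum_ne^{-\tau|n|^2}|\ft q(n)|^2
=\pi^{3/2}\iint\sum_ke^{-\frac{|x-x'+2\pi k|^2}{4\tau}}q(x)q(x')\,dx\,dx' .
\]
This is increasing in $\tau$, because $q\ge0$. For $|n|\le N$ we have $\jb n^{-2}\les\int_{N^{-2}}^\infty e^{-\tau\jb n^2}d\tau$. Hence, for any fixed $\tau_0>0$,
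\[
\sum_{|n|\le N}\jb n^{-2}|\ft q(n)|^2\les\int_{N^{-2}}^\infty e^{-\tau}\tau^{-3/2}\Theta(\tau)\,d\tau\les N\Theta(\tau_0)+C_{\tau_0}N^2 .
\]
So \eqref{big} implies $\Theta(\tau_0)\ge c_2N^2$ for large $N$, with $c_2>0$ independent of $\tau_0$.

Recall that $|\ft q(n)|\les N$. Choose $\tau_0$ so small that the term $n=0$ contributes at most $\frac13c_2N^2$ to $\Theta(\tau_0)$. Then choose $L$ so large that the same is true of the terms $|n|>L$. It follows that $\sum_{0<|n|\le L}|\ft q(n)|^2\ges N^2$.

By \eqref{shiftN}, for $0<|n|\le N$ the coefficient $\ft w(n)$ equals $-\frac\ld2\jb n^{-2}\ft q(n)$ plus a Gaussian of variance $\jb n^{-2}$. Therefore $\|\pi_Lw\|_{L^2}\ge cN$ with $\rhoo_N$-probability tending to $1$.
\end{proof}

It remains to prove the last statement of Theorem \ref{THM:main}. In both cases (ii) and (iii), there is a fixed $L$ such that $\|\pi_Lw\|_{L^2}\to\infty$ in $\rhoo_N$-probability. The function $\exp(-\|\pi_Lw\|_{L^2})$ is bounded, continuous, and strictly positive on $\mathcal D'(\T^3)\times\mathcal D'(\T^3)$, and its $\rhoo_N$-integral tends to $0$. Its integral against any probability measure is positive. Hence no subsequence of $\{\rhoo_N\}$ converges weakly to a probability measure. This completes the proof of Theorem \ref{THM:main}.

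\begin{thebibliography}{99}

\bibitem{BG} N.~Barashkov, M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020), 3339--3415.

\bibitem{BSS} N.~Barashkov, K.~Seong, P.~Sosoe, \emph{Sharp phase transition in the grand canonical $\Phi^3$ measure at critical chemical potential}, arXiv:2508.08427.

\bibitem{BoG} S.~Bobkov, F.~G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999), 1--28.

\bibitem{BoN} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{BoZ} J.~Bourgain, \emph{On the Cauchy and invariant measure problem for the periodic Zakharov system}, Duke Math. J. 76 (1994), 175--202.

\bibitem{BoH} J.~Bourgain, \emph{Invariant measures for the Gross-Piatevskii equation}, J. Math. Pures Appl. 76 (1997), 649--702.

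\bibitem{BS} D.~Brydges, G.~Slade, \emph{Statistical mechanics of the 2-dimensional focusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 182 (1996), 485--504.

\bibitem{FRS} D.~Feliciangeli, S.~Rademacher, R.~Seiringer, \emph{Persistence of the spectral gap for the Landau--Pekar equations}, Lett. Math. Phys. 111 (2021), no.~19; arXiv:2009.06430.

\bibitem{FS} D.~Feliciangeli, R.~Seiringer, \emph{The strongly coupled polaron on the torus: quantum corrections to the Pekar asymptotics}, Arch. Ration. Mech. Anal. 242 (2021), 1835--1906.

\bibitem{GLLOW} D.~Greco, G.~Li, R.~Liang, T.~Oh, Y.~Wang, \emph{Optimal divergence rate of the focusing Gibbs measures}, arXiv:2310.08783.

\bibitem{HL} Y.-S.~Hsu, C.~Labb\'e, \emph{Asymptotic of the smallest eigenvalues of the continuous Anderson Hamiltonian in $d\le3$}, arXiv:2108.12230.

\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988), 657--687.

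\bibitem{Len} E.~Lenzmann, \emph{Uniqueness of ground states for pseudorelativistic Hartree equations}, Anal. PDE 2 (2009), 1--27.

\bibitem{Lieb} E.~H.~Lieb, \emph{Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation}, Stud. Appl. Math. 57 (1977), 93--105.

\bibitem{Lu} L.~L\"u, \emph{Focusing Hartree Gibbs measures from grand-canonical Bose gases in two and three dimensions}, arXiv:2612.24610.

\bibitem{Miy} S.~J.~Miyake, \emph{Strong-coupling limit of the polaron ground state}, J. Phys. Soc. Japan 38 (1975), 181--182.

\bibitem{MVS} V.~Moroz, J.~Van Schaftingen, \emph{Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics}, J. Funct. Anal. 265 (2013), 153--184.

\bibitem{OOT1} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity}, Mem. Amer. Math. Soc. 304 (2024); arXiv:2009.03251.

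\bibitem{OOT2} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Stochastic quantization of the $\Phi^3_3$-model}, Mem. Eur. Math. Soc. 16 (2025).

\bibitem{OSeT} T.~Oh, K.~Seong, L.~Tolomeo, \emph{A remark on Gibbs measures with log-correlated Gaussian fields}, Forum Math. Sigma 12 (2024).

\bibitem{OST} T.~Oh, P.~Sosoe, L.~Tolomeo, \emph{Optimal integrability threshold for Gibbs measures associated with focusing NLS on the torus}, Invent. Math. 227 (2022), 1323--1429.

\bibitem{Seong2} K.~Seong, \emph{Invariant Gibbs dynamics for the two-dimensional Zakharov-Yukawa system}, arXiv:2111.11195.

\bibitem{Seong} K.~Seong, \emph{Phase transition of singular Gibbs measures for three-dimensional Schr\"odinger-wave system}, arXiv:2306.17013.

\bibitem{Tal} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. 6 (1996), 587--600.

\end{thebibliography}

\end{document}
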